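\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{section}{part}

\title[Optimal Regularity of the Singular Set]{Optimal Regularity of the Singular Set\\ in the Lower Dimensional Obstacle Problem\\ with Nonanalytic Data}
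\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35}
\keywords{Thin obstacle problem, Signorini problem, singular points, Newtonian potential, quasianalytic classes}

\begin{document}

\begin{abstract}
We study how the regularity of the singular set in the lower dimensional obstacle problem depends on that of the obstacle and of the hypersurface carrying it. In dimension three, for $C^{k,\alpha}$ data, the singular points of order $\kappa\le k$ lie locally on a single curve of class $C^{k-\kappa+1,\alpha}$. There are no exceptional points, the class is optimal, and smooth data give a smooth curve. In higher dimensions the analogous statement is false, but it holds up to a lower dimensional set for the top stratum and for all quadratic strata.

In every dimension, the structure theorem of Garofalo and Petrosyan holds for data of class $C^\kappa$, with no Dini condition. On a hyperplane, it accounts for the entire singular set for all obstacles in a Denjoy--Carleman class if and only if the class is quasianalytic.
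\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The lower dimensional obstacle problem}

Let $\Omega\subset\R^n$ be open, $n\ge3$, let $\M$ be a relatively closed hypersurface in $\Omega$, and let $\phi:\M\to\R$. We call $\M$ and $\phi$ the \emph{data}. They are always at least $C^2$. By a \emph{solution} we mean a function $u\in C(\Omega)$ such that
$$
\Delta u\le0\ \text{ in }\Omega,\qquad u\ge\phi\ \text{ on }\M,\qquad \Delta u=0\ \text{ in }\Omega\setminus\Lambda,
$$
where $\Lambda=\{x\in\M\mid u(x)=\phi(x)\}$ is the coincidence set. These conditions describe the local minimizers of the Dirichlet integral under the constraint $u\ge\phi$ on $\M$. If $\M$ is a hyperplane and $u$ is even with respect to it, this is the Signorini problem.

A point $x\in\Lambda$ is \emph{singular} if $\H^{n-1}(\Lambda\cap B_r(x))=o(r^{n-1})$. The set of singular points is denoted by $\Sigma$. We write $\Sigma_\kappa$ for the set of singular points at which $u-\phi$ is asymptotic, on $\M$, to a nonzero homogeneous polynomial of degree $\kappa$. The stratum $\Sigma^d_\kappa$ consists of the points where this polynomial is invariant in exactly $d$ independent directions.

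\subsection*{Recent developments}

For flat $\M$ and $\phi\in C^{\kappa+1,1}$, Garofalo and Petrosyan \cite[Theorems 2.6.3 and 2.6.5]{GP} proved that such a polynomial exists at each singular point of frequency $\kappa$ and depends continuously on the point. They deduced that countably many $d$-dimensional $C^1$ manifolds cover $\Sigma^d_\kappa$. Garofalo and Ros-Oton \cite{GR} lowered the assumption to $\phi\in C^{\kappa,\gamma}$, $\gamma>0$. Colombo, Spolaor, and Velichkov \cite{CSV} obtained $C^{1,\log}$ manifolds. See also Savin and Yu \cite{SY} and, for variable coefficients under a symmetry assumption, \cite{JPS}.

The work closest to ours is that of Fern\'andez-Real and Jhaveri \cite{FJ}, which builds on Figalli and Serra \cite{FiS}. For flat $\M$ and analytic $\phi$, they cover the strata $\Sigma_2^d$ and $\Sigma_\kappa^{n-2}$ by $C^2$ manifolds, up to sets of lower dimension. For $\phi=0$, Franceschini and Serra \cite{FrS} cover the whole free boundary by $C^{1,1}$ manifolds, up to dimension $n-3$. Smooth coverings, again with exceptional sets, are known for the classical obstacle problem \cite{FZ} and for the thin Stefan problem \cite{CCT}. On the negative side, a smooth obstacle may produce points of infinite order, and the coincidence set can then be essentially arbitrary \cite{FR}.

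\subsection*{Main results}

Since $u\equiv0$ is a solution for every $\phi\le0$, the singular set can be no better than the zero set of a nonnegative function as regular as the data. We ask whether it can be worse. In the first two results below $\M$ may be curved, and no symmetry is assumed.

\begin{enumerate}
\item For data of class $C^\kappa$, the conclusions of \cite{GP} hold at order $\kappa$, with a single $C^1$ manifold near each point (Theorem~\ref{thm:A}). The hypothesis cannot be lowered to $C^{\kappa-1,1}$, and under it the class $C^1$ is optimal.
\item For data of class $C^{k,\alpha}$ and $n=3$, each $\Sigma_\kappa$, $\kappa\le k$, lies locally on one curve of class $C^{k-\kappa+1,\alpha}$, and every such curve occurs. Smooth data give a smooth curve. For $n\ge4$ we obtain manifolds of the same optimal class for $\Sigma_2^d$ and $\Sigma_\kappa^{n-2}$, up to a set of codimension one in the stratum (Theorem~\ref{thm:B}).
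\item For $n\ge4$ that exceptional set cannot be removed, even for a smooth obstacle on a hyperplane (Theorem~\ref{thm:counter}).
\item For a quasianalytic obstacle on a hyperplane, every singular point has finite order. In any other Denjoy--Carleman class, every compact null set is a singular set (Theorem~\ref{thm:C}).
\end{enumerate}

Our method is to regard $u$ as the potential of the positive measure $-\Delta u$, and to follow the Taylor polynomial of the part of this potential generated outside a shrinking ball. Following a polynomial from scale to scale is in the spirit of \cite{ASW}. We use three other known ideas: testing $\Delta u$ against a harmonic polynomial that is positive on the thin space \cite[Lemma 1.3.4]{GP}, Monneau's comparison with a nonnegative polynomial \cite{Mo,GP}, and the fact that sets of codimension two have zero capacity, as exploited in \cite{FiS,FJ}. The exceptional points on a curve are eliminated by counting zeros of polynomials.

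\subsection*{Structure of the paper}

The paper has three parts, according to the regularity of the data.
\begin{itemize}
\item Part~\ref{part:1} treats $C^k$ data. It contains the potential estimates, a Monneau type inequality, and the structure theorem.
\item Part~\ref{part:2} treats $C^{k,\alpha}$ and $C^\infty$ data, and ends with the counterexample.
\item Part~\ref{part:3} treats quasianalytic obstacles.
\end{itemize}
The last section says what remains open.

\part{Data of Class $C^k$}\label{part:1}

\section{Normalization}

Our statements are local. Let the data be $C^k$, $k\ge2$, and let $B'_r(x)$ denote balls in $\R^{n-1}$. After a rigid motion and a dilation, the relevant part of $\M$ is the graph $X(z)=(z,\psi(z))$, $z\in B'_3$, where $\psi\in C^k(\R^{n-1})$ has compact support. We identify subsets of this graph with their projections.

Let $G(\xi)=c_n|\xi|^{2-n}$ be the fundamental solution of $-\Delta$. Let $\mu\ge0$ be the measure $-\Delta u$, restricted to the graph and projected to $B_3'$. Put $w=(u-\phi)\circ X$ and $K(z,\eta)=G(X(z)-X(\eta))$. Then in $\overline{B'_2}$
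$$
w=f+\int K(\cdot,\eta)\,d\mu(\eta)\ge0,\qquad w=0\ \text{ on }\supp\mu,
$$
where $f$ is as regular as the data. For $x\in\overline{B_1'}$ and $0\le\rho<r\le1$ set
\begin{gather*}
f_{r}=f+\int_{|\eta-x|\ge r}K(\cdot,\eta)\,d\mu(\eta),\qquad m(r)=r^{2-n}\mu(B_r'(x)),\\
I_j(\rho,r)=\int_{\rho\le|\eta-x|<r}|\eta-x|^{2-n-j}\,d\mu(\eta),\qquad J_j(r)=1+I_j(r,1).
\end{gather*}
For $j\le k$, let $a_j(r)$ be the homogeneous term of degree $j$ in the Taylor expansion of $f_r(x+\cdot)$ at $0$. We display the center $x$ only when it varies. Constants may depend on $u$, the data and $k$. They do not depend on $x$, except in the proof of Lemma~\ref{lem:point}. For a polynomial $P$, $|P|$ is the sum of the absolute values of its coefficients.

Let $\omega(r)\ge r$ be a modulus of continuity of $D^kf$ and $D^k\psi$. The chain rule gives $|D_z^jK|\le C|z-\eta|^{2-n-j}$ for $j\le k$, and $D^k\psi$ enters $D^k_zK$ only multiplied by $\nabla G$. Hence, for $j\le k$ and $|z-x|\le r/2$,
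\begin{gather}
|a_j(\rho)-a_j(r)|\le CI_j(\rho,r),\qquad |D^jf_r(z)|\le CJ_j(r),\label{eq:coef}\\
|D^jf_r(z)-D^jf_r(x)|\le C|z-x|J_{j+1}(r)+C\omega(|z-x|)J_1(r).\label{eq:osc}
\end{gather}
The last term is needed only when $j=k$. If $I_j(0,1)<\infty$, the limits $a_i(0):=a_i(0+)$ exist for $i\le j$.

Once a degree $1\le j\le k$ has been chosen, we write $J=J_j$ and
\begin{gather*}
F_r(z)=r^{-j}f_r(x+rz),\quad z\in\overline{B'_{1/2}},\qquad w_r(z)=r^{-j}w(x+rz),\\
\mu_r(A)=r^{2-n-j}\mu(x+rA),\qquad \nu(r)=\mu_r(B_1')=r^{-j}m(r),\\
R(r)=\|F_r-a_j(r)\|_{C^2}+\nu(r).
\end{gather*}
Below, $\capa$ is the Newtonian capacity in $\R^n$, and $F^-=\max\{-F,0\}$. We refer to \cite{La} for elementary potential theory.

\begin{lemma}[Potential estimates]\label{lem:pot} We have
\begin{enumerate}
\item[(a)] $\nu(r/2)\le C\capa(\{F_r\le0\})\,\sup F_r^-$;
\item[(b)] $\int_{B'_{1/2}} F_r^-\le C\nu(r)$;
\item[(c)] $0\le w_r-F_r\le\sup F_r^-+C\nu(r)$ in $B'_{1/4}$;
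\item[(d)] $\mu_r\le C\|F_r\|_{C^2}\,dz$ in $B'_{1/4}$.
\end{enumerate}
In particular, $\mu$ has a bounded density in $B'_{5/4}$.
\end{lemma}

\begin{proof}
By scaling we may take $x=0$ and $r=1$, since the first two derivatives of $\psi$ remain bounded. Let $V\ge0$ be the potential in $\R^n$ of $\mu|_{B_1'}$, lifted to the graph. Thus $V\circ X=w-F$, where $F=F_1$.

The measure $\mu|_{B'_{1/2}}$ is supported in $\{F\le0\}$, and on its support its potential is at most $\sup F^-$. Since $K\ge c|z-\eta|^{2-n}$, this gives (a). By the maximum principle the same bound on the potential holds everywhere, which gives (c). For (b), integrate $F^-\le V\circ X$.

For (d), put $A=\|F\|_{C^2}$ and $s=|\xi_n-\psi(\xi')|$. Take $\zeta\in C_0^\infty(B'_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B'_{1/3}$. For a small constant $\delta$, the function
$$
-(\zeta F)(\xi')+A\big((1-s/\delta)^2-1\big)
$$
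is subharmonic in $\{0<s<\delta\}$. It is at most $V$ on $\{s=0\}$, and it is nonpositive where $s=\delta$ or $\zeta=0$. So it lies below $V$ in $\{s<\delta\}$. If $\xi_0=X(\eta)$ with $\eta\in\supp\mu\cap B'_{1/4}$, the two functions agree at $\xi_0$, and hence $V(\xi)\ge V(\xi_0)-CA|\xi-\xi_0|$ near $\xi_0$. The mean value formula now shows that $-\Delta V$ has mass at most $CA\rho^{n-1}$ in $B_\rho(\xi_0)$ for small $\rho$. This is (d).
\end{proof}

\section{Known results}\label{sec:known}

\subsection{The frequency}
Let $v\not\equiv0$ be an even solution with zero obstacle on a hyperplane through $0$. Then $|v|$ is subharmonic, and the frequency
$$
N(r,v)=r\int_{B_r}|\nabla v|^2\Big/\int_{\partial B_r}v^2
$$
is nondecreasing. It is the derivative with respect to $\log r$ of the logarithm of the quadratic mean of $v$ on $\partial B_r$. It is constant only if $v$ is homogeneous, and the blowups of $v$ at $0$ are nonzero homogeneous solutions of degree $N(0+,v)$. See \cite{ACS,GP}.

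For even $\kappa\ge2$ we need two more facts. A $\kappa$-homogeneous solution is a harmonic polynomial \cite[Lemma 1.3.3]{GP}. There is $\sigma_\kappa\in(0,1)$ such that no nonzero homogeneous solution has degree in $[\kappa-\sigma_\kappa,\kappa)$ \cite[Theorem 4]{CSV}.

\subsection{Extension theorems}
We use Whitney's theorem \cite{Wh} in the following form. Let $w$ be a bounded function defined near the closure of a bounded set $E$. Suppose that there are polynomials $T_x$ of degree at most $k$ such that $w(z)=T_x(z)+o(|z-x|^k)$, uniformly for $x\in E$. Then some $\Phi\in C^k$ has Taylor polynomial $T_x$ at each $x\in E$. If the remainder is $O(|z-x|^{k+\alpha})$, one can take $\Phi\in C^{k,\alpha}$. If the hypothesis holds for all $k$, one can take $\Phi\in C^\infty$. (Whitney's compatibility conditions follow by comparing $T_x$ and $T_{x'}$ in $B'_{|x-x'|}(x)$.)

We also use two results of Merrien \cite{Me}. Let $y$ be a function on a compact subset of $\R$, and let $y[Z]$ be its divided difference on a finite set $Z$. If $|y[Z]|\le C(\diam Z)^{\alpha-1}$ whenever $Z$ has $\ell+2$ points, where $0<\alpha<1$, then $y$ has a $C^{\ell,\alpha}$ extension. If $y$ has a $C^\ell$ extension for every $\ell$, then it has a $C^\infty$ extension.

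\section{Singular set: statement of main results}

\begin{definition}[Order and dimension]
For $\kappa\le k$, let $\Sigma_\kappa$ be the set of $x\in\Sigma$ at which
\begin{equation}\label{eq:exp}
w(z)=p_x(z-x)+o(|z-x|^\kappa)
\end{equation}
for a $\kappa$-homogeneous polynomial $p_x\not\equiv0$ on $\R^{n-1}$. Then $p_x\ge0$ and $\kappa$ is even. The \emph{spine} of $p_x$ is the subspace $\{\xi\mid\xi\cdot\nabla p_x\equiv0\}$. We let $\Sigma_\kappa^d$ be the set of $x\in\Sigma_\kappa$ whose spine has dimension $d$, so that $0\le d\le n-2$.
\end{definition}

These sets do not depend on the chart. In the setting of \cite{GP} they are the sets defined there through the frequency.

\begin{theorem}[Structure of the singular set]\label{thm:A}
Let the data be $C^k$, $k\ge2$.
\begin{enumerate}
\item[(i)] If $x\in\Sigma$, then either $x\in\Sigma_\kappa$ for some $\kappa\le k$, or $w(z)=o(|z-x|^k)$.
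\item[(ii)] For $\kappa\le k$, the set $\Sigma_\kappa$ is locally closed. On it, $p_x$ is continuous in $x$ and \eqref{eq:exp} holds locally uniformly.
\item[(iii)] Near a point of $\Sigma^d_\kappa$, all of $\Sigma_\kappa$ lies in one $d$-dimensional $C^1$ manifold.
\end{enumerate}
\end{theorem}

\begin{remark}
The case $\kappa=k$ is included, and one cannot go further. Let $E\subset\R^{n-1}$ be a self-similar Cantor set of dimension strictly between $n-2$ and $n-1$, and let $-\phi$ be the $\kappa$-th power of the regularized distance to $E$. Then $\phi\in C^{\kappa-1,1}$ and $u\equiv0$ is a solution with $\Sigma=E$. At each $x\in E$, $\sup_{B'_r(x)}(u-\phi)$ is comparable to $r^\kappa$. Yet $E$ is not covered by countably many manifolds of dimension $n-2$. The optimality of the class $C^1$ in (iii) follows from Proposition~\ref{prop:converse}.
\end{remark}

\section{A Monneau type inequality}

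The next lemma replaces the monotonicity formula \cite[Theorem 1.4.3]{GP}. Its error term is a supremum over scales rather than an integral, which is why no Dini condition is needed.

\begin{lemma}[Monneau type inequality]\label{lem:monneau}
Let $j$ be even. There is $r_0>0$ such that for $0<\rho<r\le r_0$ and every $j$-homogeneous polynomial $P\ge0$,
\begin{equation}\label{eq:M}
I_j(\rho,r)\le C|a_j(r)-P|+C\sup_{\rho\le s\le2r}R(s).
\end{equation}
Moreover, if $I_j(0,1)<\infty$ and $a_j(0)=0$, then for $r\le r_0$
\begin{equation}\label{eq:neg}
|a_j(r)|\le C\int_{B'_{1/2}}a_j(r)^-.
\end{equation}
\end{lemma}

\begin{proof}
1) Let $G_j(\cdot,\eta)$ be the term of degree $j$ in the Taylor expansion of $G(\cdot-\eta)$ at $0$. It is a multiple of the zonal harmonic with pole $\eta$. More precisely,
$$
\int_{\partial B_1}G_j(\cdot,\eta)\,h=c_j|\eta|^{2-n-2j}h(\eta),\qquad c_j>0,
$$
for every $j$-homogeneous harmonic polynomial $h$.

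Put $L=DX(x)$ and $T=L\R^{n-1}$. For a $j$-homogeneous polynomial $p$ on $\R^{n-1}$, let $\tilde p$ be the harmonic extension of $p\circ L^{-1}$ that is even with respect to $T$. Define
$$
\langle p,q\rangle=c_j^{-1}\int_{\partial B_1}\tilde p\,\tilde q.
$$
The associated norm $\|\cdot\|$ is equivalent to $|\cdot|$, uniformly in $x$.

Let $K_j(\cdot,\eta)$ be the term of degree $j$ of $K(x+\cdot,\eta)$. Replacing $X$ by its linearization at $x$ changes it by $O(|\eta-x|^{3-n-j})$. Also, $G_j(\cdot,L(\eta-x))$ is even with respect to $T$. Therefore, writing $\eta-x=s\theta$ with $|\theta|=1$,
\begin{equation}\label{eq:repr}
\langle K_j(\cdot,\eta),q\rangle=s^{2-n-j}\big(|L\theta|^{2-n-2j}q(\theta)+O(s|q|)\big).
\end{equation}
Write $a=a_j$ and $I=I_j(\rho,r)$, and let $q_0(z)=|Lz|^j$. For $r\le r_0$, \eqref{eq:repr} gives
\begin{equation}\label{eq:pos}
\langle a(\rho)-a(r),q_0\rangle\ge cI.
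\end{equation}
By invariance under the rotations of $T$, $\langle p,q_0\rangle$ is a positive multiple of the integral of $p\circ L^{-1}$ over the unit sphere of $T$. If $a(0)=0$, we obtain
$$
|a(r)|\le CI_j(0,r)\le-C\langle a(r),q_0\rangle\le C\int_{B'_{1/2}} a(r)^-.
$$

2) Since $\mu$ has a bounded density, $a$ is absolutely continuous on $[\rho,r]$, and
$$
\|a(\rho)-P\|^2-\|a(r)-P\|^2=2\int_{\rho\le s<r}\langle K_j(\cdot,\eta),a(s)-P\rangle\,d\mu(\eta).
$$
For $\eta=x+s\theta\in\supp\mu$ we have $F_{2s}(\theta/2)\le0$. Also $|a(s)-a(2s)|\le C\nu(2s)$. Hence
$$
(a(s)-P)(\theta)\le CR(2s).
$$
Furthermore, $|a(s)-P|\le|a(r)-P|+CI$. Using \eqref{eq:pos} on the left and \eqref{eq:repr} on the right, we find
$$
I^2\le C|a(r)-P|^2+CI\Big(\sup_{\rho\le s\le2r}R(s)+r|a(r)-P|+rI\Big).
$$
For small $r_0$ this gives \eqref{eq:M}.
\end{proof}

\section{Singular set: proofs}

Given $\sigma\in(0,1)$ and a function $h\ge0$ on $(0,1]$, put
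$$
h^*(r)=\sup_{0<s\le1}\min\{s/r,r/s\}^\sigma h(s).
$$
Then $h\le h^*=h^{**}$. From now on constants may depend on $\sigma$. Summing over dyadic annuli, we get
\begin{equation}\label{eq:star}
J^*\le J+C\nu^*,\qquad rI_{j+1}(r,1)+\sum_{i<j}r^{i-j}I_i(0,r)\le C\nu^*(r).
\end{equation}
Suppose that
\begin{equation}\label{eq:hyp}
\nu^*<\infty\quad\text{and}\quad a_i(0)=0\ \text{ for all }i<j.
\end{equation}
Then \eqref{eq:coef}, \eqref{eq:osc} and \eqref{eq:star} give
\begin{equation}\label{eq:R}
R\le C(\nu^*+\omega_j),\qquad
\omega_j(r):=\begin{cases}r,&j<k,\\ \omega(r)J_1(r),&j=k.\end{cases}
\end{equation}
In particular $\omega_j\le\omega J$ and $\|F_r\|_{C^2}\le C(J+\nu^*)(r)$.

Finally, suppose that $\nu(r/4)\le\delta(r)h(r)$, where $\delta(0+)=0$. Then for every $\epsilon>0$
\begin{equation}\label{eq:absorb}
\nu^*(r)\le C_\epsilon r^\sigma+\epsilon h^*(r).
\end{equation}
Indeed, choose $s_\epsilon$ so that $4\delta(4s)\le\epsilon$ for $s\le s_\epsilon$, and treat $s\le s_\epsilon$ and $s>s_\epsilon$ separately in the definition of $\nu^*$.

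\begin{lemma}[Convergence criterion]\label{lem:conv}
Let $j$ be even. Suppose that at every point of a set $E\subset\overline{B_1'}$ we have \eqref{eq:hyp} and
$$
\nu(r/4)\le\delta(r)\big(J(r)+\nu^*(r)\big),
$$
where $\delta(0+)=0$ and $\delta$ does not depend on the point. Then $J$ is uniformly bounded on $E$, and $a_j(0)\ge0$. Moreover, $I_j(0,r)\to0$, $R(r)\to0$, and $w_r\to a_j(0)$ in $B'_{1/4}$, uniformly on $E$.
\end{lemma}

\begin{proof}
By \eqref{eq:star} and \eqref{eq:absorb}, $\nu^*\le C_\epsilon r^\sigma+C\epsilon(J+\nu^*)$. Since $\nu^*$ is finite and $J\ge1$, we get $\nu^*=o(J)$, and so $R=o(J)$, uniformly on $E$. The function $J$ is nonincreasing. Thus, for a small fixed $r$, \eqref{eq:M} with $P=0$ gives $J(\rho)\le CJ(r)+\frac12J(\rho)$ for all $\rho<r$. Hence $J$ is bounded and $R\to0$.

By Lemma~\ref{lem:pot}(b), $\int_{B'_{1/2}} a_j(r)^-\to0$. The polynomials $a_j(r)$ are bounded, so their distance from the cone of nonnegative polynomials tends to $0$. A second use of \eqref{eq:M} gives $I_j(0,r)\to0$. Therefore $F_r\to a_j(0)\ge0$, and Lemma~\ref{lem:pot}(c) gives the convergence of $w_r$.
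\end{proof}

\begin{lemma}[Expansion and nondegeneracy]\label{lem:point}
Let $x\in\Sigma\cap\overline{B_1'}$. Then one of the following holds.
\begin{enumerate}
\item[(a)] For some $\kappa\le k$ we have $x\in\Sigma_\kappa$, $I_\kappa(0,1)<\infty$, $a_i(0)=0$ for $i<\kappa$, and $a_\kappa(0)=p_x$.
\item[(b)] $m(r)+\sup_{B'_r(x)}w=o(r^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\sup\{\beta\mid m(r)=O(r^\beta)\}$, so that $\lambda\ge1$. Let $j\le k$ be the largest integer such that $j-1<\lambda$ and $a_i(0)=0$ for all $i<j$. Since $a_0(0)=w(x)=0$, we have $j\ge1$. Choose $\sigma\in(0,1)$ with $j-\sigma<\lambda$. Then \eqref{eq:hyp} holds. Also $\omega_j\to0$, because $j=k$ forces $\lambda>1$, and then $J_1$ is bounded.

Since $\Lambda$ has density zero at $x$, Lemma~\ref{lem:pot}(d) gives
\begin{equation}\label{eq:dens}
\nu(r/4)\le\delta(r)\|F_r\|_{C^2},\qquad\delta(0+)=0.
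\end{equation}
If $j$ is even, Lemma~\ref{lem:conv} applies with $E=\{x\}$. If in addition $a_j(0)\ne0$, we obtain (a).

In the remaining cases \eqref{eq:neg} holds. For even $j$ this is Lemma~\ref{lem:monneau}, and for odd $j$ it is true of every homogeneous polynomial of degree $j$. By Lemma~\ref{lem:pot}(b) and \eqref{eq:R}, it follows that $\|F_r\|_{C^2}\le C(\nu^*+\omega_j)$. Now \eqref{eq:dens} and \eqref{eq:absorb} yield
$$
\nu^*(r)+\|F_r\|_{C^2}\le C\big(r^\sigma+\omega_j^*(r)\big)\to0.
$$
If $j<k$, the right-hand side is $O(r^\sigma)$. Then $\lambda>j$ and $a_j(0)=0$, contrary to the choice of $j$. So $j=k$, and (b) follows from Lemma~\ref{lem:pot}(c).
\end{proof}

The density of $\Lambda$ is not known to vanish uniformly, so uniformity in $x$ needs a separate argument. For even $\kappa\le k$ put
$$
\Lambda_\kappa=\{x\in\overline{B_1'}\mid I_\kappa(0,1)<\infty\text{ and }a_i(0)=0\text{ for }i<\kappa\}.
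$$
From now on $j=\kappa$ and $\sigma=\sigma_\kappa$.

\begin{lemma}[Uniform smallness of the measure]\label{lem:unif}
As $r\to0$, $\nu(x,r)/J(x,r)\to0$ uniformly for $x\in\Lambda_\kappa$.
\end{lemma}

\begin{proof}
1) Suppose that $\nu(x_l,s_l)\ge\epsilon J(x_l,s_l)$, where $x_l\in\Lambda_\kappa$ and $s_l\to0$. All quantities below are centered at $x_l$, and constants may depend on $\epsilon$. Choose $r_l\le s_l$ with
$$
2r_l^\sigma\nu(r_l)\ge\sup_{s\le s_l}s^\sigma\nu(s),
$$
and put $\nu_l=\nu(r_l)$. Then $\nu(s)\le2\nu_l(r_l/s)^\sigma$ for $s\le s_l$. Hence $J(r_l)\le J(s_l)+C\nu_l\le C\nu_l$, and so $\nu(s)\le\nu_l+J(r_l)\le C\nu_l$ for $s\ge r_l$. By \eqref{eq:R},
$$
\nu(tr_l)+\|F_{tr_l}\|_{C^2}\le C\nu_l\max\{1,t^{-\sigma}\},\qquad0<t\le1/r_l.
$$
Put $\Theta(t)=\max\{t^\kappa,t^{\kappa-\sigma}\}$. By Lemma~\ref{lem:pot}(c),(d), on any fixed ball and for large $l$, we have $w_{r_l}/\nu_l\le C\Theta(|z|)$, and $\mu_{r_l}/\nu_l$ has density at most $C\Theta(|z|)/|z|$.

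Pass to a subsequence along which $DX(x_l)\to L$, the measures converge weakly to $\mu_\infty$, and $w_{r_l}/\nu_l\to w_\infty$ locally uniformly. The last convergence holds because potentials of bounded densities are equicontinuous. Then $w_\infty\ge0$, $w_\infty=0$ on $\supp\mu_\infty$, and
$$
\mu_\infty(B_1')=1,\qquad\int_{|\eta|\ge1}|\eta|^{2-n-\kappa}\,d\mu_\infty<\infty.
$$

2) For $\xi\in\R^n$ define
$$
v_0(\xi)=\int\Big(G(\xi-L\eta)-\sum_{i<\kappa}G_i(\xi,L\eta)-\mathbf 1_{\{|\eta|\ge1\}}G_\kappa(\xi,L\eta)\Big)d\mu_\infty(\eta).
$$
Splitting the integral at $|\eta|=2|\xi|$, we see that $|v_0|\le C\Theta(|\xi|)$.

For $t\ge1$, let $V_t(z)=\int_{B'_t}G(Lz-L\eta)\,d\mu_\infty(\eta)$. By \eqref{eq:osc} and the bound $J(r_l)\le C\nu_l$, the function $w_\infty-V_t$ differs from a polynomial of degree at most $\kappa$ by at most $C|z|^{\kappa+1}/t$ for $|z|\le ct$. The same is true of $v_0\circ L-V_t$. Letting $t\to\infty$, we conclude that $w_\infty-v_0\circ L$ is a polynomial of degree at most $\kappa$. It is $O(\Theta(|z|))$, and so it is $\kappa$-homogeneous.

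Add to $v_0$ the harmonic extension of this polynomial that is even with respect to the hyperplane $L\R^{n-1}$. We obtain an even solution $v$ in $\R^n$, with zero obstacle on that hyperplane, such that $|v|\le C\Theta(|\xi|)$ and $\Delta v\ne0$. The growth bound gives
$$
\kappa-\sigma\le N(0+,v)\le N(\infty,v)\le\kappa.
$$
By Section~\ref{sec:known}, $N\equiv\kappa$ and $v$ is a harmonic polynomial. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (i) is contained in Lemma~\ref{lem:point}.

By Lemma~\ref{lem:unif}, Lemma~\ref{lem:conv} applies to $E=\Lambda_\kappa$. For small $0<\rho<r$, the quantities $I_\kappa(\rho,r)$ and $a_i(r)$ are continuous in $x$, because $\mu$ has a bounded density. The uniform convergence in Lemma~\ref{lem:conv} therefore shows that $\Lambda_\kappa$ is compact and that $p_x:=a_\kappa(0)$ is continuous on it. It also gives \eqref{eq:exp} uniformly on $\Lambda_\kappa$. If $p_x\ne0$, then \eqref{eq:exp} forces $\Lambda$ to have density zero at $x$. Together with Lemma~\ref{lem:point}, this gives
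$$
\Sigma_\kappa\cap\overline{B'_1}=\{x\in\Lambda_\kappa\mid p_x\ne0\},
$$
and (ii) follows.

For (iii) we argue as in \cite{GP}. Let $0\in\Sigma^d_\kappa$, and choose coordinates $z=(t,y)\in\R^d\times\R^{n-1-d}$ in which the spine of $p_0$ is $\{y=0\}$. The spine is the common kernel of the linear forms $\partial^\beta p_0$, $|\beta|=\kappa-1$. So there is a vector valued operator $\D$ with constant coefficients, homogeneous of order $\kappa-1$, such that
\begin{equation}\label{eq:D}
\D p_0=y.
\end{equation}
Whitney's theorem gives $\Phi\in C^\kappa$ with Taylor polynomial $p_x(\cdot-x)$ at each $x\in\Lambda_\kappa$. The $C^1$ map $\D\Phi$ vanishes on $\Lambda_\kappa$, and its differential at $x\in\Lambda_\kappa$ is $\D p_x$. By \eqref{eq:D}, its zero set is a $d$-dimensional $C^1$ manifold near $0$.
\end{proof}

\part{Data of Class $C^{k,\alpha}$ and $C^\infty$}\label{part:2}

\section{Higher regularity: statement of main results}

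\begin{definition}[Definite points]
A point $x\in\Sigma_\kappa$ is \emph{definite} if $p_x$ vanishes only on its spine.
\end{definition}

This condition was singled out in \cite{FJ}. It holds at every point of $\Sigma_2$ and at every point of $\Sigma_\kappa^{n-2}$.

\begin{theorem}[Optimal regularity of the singular set]\label{thm:B}
Let the data be $C^{k,\alpha}$, $0<\alpha<1$. Let $x_0\in\Sigma^d_\kappa$ be definite, with $\kappa\le k$ and $d\ge1$. Then there are a neighborhood $V$ of $x_0$ and a $d$-dimensional manifold $S\subset\M$ of class $C^{k-\kappa+1,\alpha}$ such that
\begin{enumerate}
\item[(i)] $(\Sigma_\kappa\cap V)\setminus S$ has Hausdorff dimension at most $d-1$;
\item[(ii)] $\Sigma_\kappa\cap V\subset S$ if $d=1$.
\end{enumerate}
If the data are $C^\infty$, one can take $S$ of class $C^\infty$.
\end{theorem}

When $n=3$, a point of $\Sigma_\kappa$ is either definite with $d=1$, or it has $d=0$ and is isolated in $\Sigma_\kappa$ by Theorem~\ref{thm:A}. This gives the following.

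\begin{corollary}[Dimension three]
Let $n=3$. For $C^{k,\alpha}$ data, $0<\alpha<1$, and $\kappa\le k$, the set $\Sigma_\kappa$ is contained, near each of its points, in one curve of class $C^{k-\kappa+1,\alpha}$. For $C^\infty$ data the curve can be taken $C^\infty$.
\end{corollary}

The next two results show that the class of $S$ cannot be improved, and that (ii) does not extend to $d\ge2$.

\begin{proposition}[Every such manifold occurs]\label{prop:converse}
Let $2\le\kappa\le k$ be even, $0\le\alpha<1$, and $1\le d\le n-2$. Let $E$ be a compact subset of the graph of a map $Y:\R^d\to\R^{n-1-d}$ of class $C^{k-\kappa+1,\alpha}$. Then there is $\phi\in C^{k,\alpha}(\R^{n-1})$ for which $u\equiv0$ is a solution with $\Sigma=\Sigma^d_\kappa=E$.
\end{proposition}

\begin{proof}
Let $S$ be the graph. At each point of $S$, the function $|y-Y(t)|^\kappa$ has a polynomial expansion with remainder $O(r^{k+\alpha})$, or $o(r^k)$ if $\alpha=0$, locally uniformly. To see this, replace $Y$ by its Taylor polynomial. Whitney's theorem gives $\Phi\in C^{k,\alpha}$ with $\Phi=|y-Y(t)|^\kappa+o(\dist(\cdot,S)^\kappa)$ near $E$. In particular $\Phi\ge0$ near $E$. Take $\phi=-\zeta\Phi-\Phi_0$. Here $\zeta\ge0$ is a cutoff function equal to $1$ near $E$ and supported where $\Phi\ge0$, and $\Phi_0\ge0$ is smooth and vanishes exactly on $E$, to infinite order.
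\end{proof}

\begin{theorem}[Failure in higher dimensions]\label{thm:counter}
Let $n\ge4$. There are an integer $N$, a $C^\infty$ obstacle on a hyperplane, and a solution with $0\in\Sigma_2^{n-2}$, such that no $(n-2)$-dimensional $C^N$ manifold contains all points of $\Sigma_2$ near $0$.
\end{theorem}

\section{A normal form at each scale}

Assume the hypotheses of Theorem~\ref{thm:B}, with $x_0=0$. We keep $j=\kappa$, the coordinates $z=(t,y)$, and the operator $\D$ from \eqref{eq:D}. By Theorem~\ref{thm:A}, for small $\delta$ the set $E=\Sigma_\kappa\cap\overline{B'_\delta}$ is compact and lies on a $C^1$ graph over the $t$-space with Lipschitz constant at most $1$. We may also assume that
$$
p_x(0,y)\ge c|y|^\kappa,\qquad|\D p_x(z)-y|\le|z|/10\qquad\text{for }x\in E.
$$
The first inequality is our only use of definiteness. The choice of $E$ does not depend on $k$ or $\alpha$.

In this section and the next, radii $r,\rho$ are small and dyadic. The symbols $O$ and $o$ refer to $r\to0$, and are uniform in $x\in E$ unless we say otherwise. For polynomials they refer to the coefficients. Put
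$$
\ell=k-\kappa+1,\qquad\tau=\ell-1+\alpha,\qquad b(x,r)=r^\tau\max\Big\{1,\sup_{r\le s\le1}s^{-\tau}\nu(x,s)\Big\}.
$$
By Lemma~\ref{lem:conv}, $\nu$ is bounded and $\nu=o(1)$. Hence $b=o(1)$.

Let $P=P_{x,r}$ be the Taylor polynomial of degree $k$ of $F_r$ at $0$. Let $P^{(i)}$ be its part of degree $i$. Write $P=P^{<}+P^{\ge}$, where $P^<$ collects the degrees below $\kappa$. We have $\nu(s)\le C\min\{1,b(s/r)^\tau\}$ for $s\ge r$, and $k-\kappa<\tau<k+1-\kappa$. Summing \eqref{eq:coef} and \eqref{eq:osc} over dyadic annuli, we obtain
\begin{equation}\label{eq:P}
\sup|F_r-P|\le Cb,\qquad|P^{(i)}|\le Cb^{(i-\kappa)/\tau}\quad(\kappa<i\le k),\qquad P=p_x+o(1).
\end{equation}

We attach two polynomials to $P$. Let $Y=Y_{x,r}$ be the Taylor polynomial of degree $\ell$ at $t=0$ of the function $y(t)$ defined by $\D P^{\ge}(t,y)=0$, $y(0)=0$. Let $g^\ge$ be the sum of the monomials of $P^\ge(t,y+Y(t))$ that have total degree at most $k$ and degree less than $\kappa$ in $y$. Set
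$$
g=g_{x,r}=P^<+g^\ge,\qquad e=e(x,r)=|g|+b.
$$
Thus $g$ measures the failure of $P$ to vanish to order $\kappa$ along a $d$-dimensional manifold.

Both $Y$ and $g$ are smooth functions of $P$ wherever the matrix $\partial_y\D P^{(\kappa)}$ is invertible. They also commute with dilations. If $P$ is replaced by $\theta^{-\kappa}P(\theta\,\cdot)$, they are replaced by $\theta^{-1}Y(\theta\,\cdot)$ and $\theta^{-\kappa}g(\theta\,\cdot)$.

\begin{lemma}[Normal form]\label{lem:normal}
We have
\begin{equation}\label{eq:nf}
\D P^\ge(t,Y(t))=O(b),\qquad P^\ge(t,y+Y(t))=g^\ge(t,y)+H(t,y)+O(b).
\end{equation}
Here every monomial of $H$ has degree at least $\kappa$ in $y$, and $H\ge0$ in $B_1'$. Moreover, $\nu(x,r)=o(e(x,r))$.
\end{lemma}

\begin{proof}
Let $\theta=b^{1/\tau}$. By \eqref{eq:P}, $P^\ge=\theta^{-\kappa}Q(\theta\,\cdot)$, where $Q$ is bounded and $Q^{(\kappa)}=P^{(\kappa)}$. So the terms of degree $i$ in $P^\ge(t,y+Y(t))$ are $O(\theta^{i-\kappa})$. Those in $\D P^\ge(t,Y(t))$ are $O(\theta^{i-1})$, and they vanish for $i\le\ell$. Since $\theta^\ell\le b$, this gives \eqref{eq:nf}, with $H=P^{(\kappa)}(0,y)+O(\theta|y|^\kappa)\ge0$ in $B'_1$.

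It follows that $F_r\ge-Ce$. Next, $\{F_r\le0\}\subset\{p_x\le o(1)\}$. The $p_x$ form a compact family of nonzero polynomials on $\R^{n-1}$, and the zero set of each has zero capacity in $\R^n$. By outer regularity of the capacity, $\capa(\{F_r\le0\})=o(1)$. Lemma~\ref{lem:pot}(a) now gives $\nu(r/2)=o(e(r))$.

By \eqref{eq:coef}, $P_{x,r/2}=2^\kappa P_{x,r}(\cdot/2)+O(\nu(r))$. Therefore
\begin{equation}\label{eq:scale}
g_{x,r/2}=2^\kappa g_{x,r}(\cdot/2)+O(\nu(r)),\qquad Y_{x,r/2}=2Y_{x,r}(\cdot/2)+O(\nu(r)).
\end{equation}
Also $\nu(r)\le b(r)\le2^\tau b(r/2)\le Cb(r)$. So $e(r)$ and $e(r/2)$ are comparable, and the last assertion follows.
\end{proof}

For $0\le q\le\ell$, split $e$ into its low and high order parts:
$$
e_q^-=\sum_{i<\kappa+q}|g^{(i)}|,\qquad e_q^+=e-e_q^-.
$$
In particular $e_0^-=|P^<|$, $e_\ell^-=|g|$, and $e_q^+\ge e_\ell^+=b$.

\begin{lemma}[Change of scale]\label{lem:scale}
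Let $0\le q\le\ell$ and $\eta>0$. The following hold for all sufficiently small $r$, uniformly on $E$.
\begin{enumerate}
\item[(a)] If $e_q^-\ge\eta e_q^+$ at the radius $r$, then the same is true at $r/2$, and
$$
\frac{e_q^+}{e_q^-}(r/2)\le2^{-\alpha/2}\,\frac{e_q^+}{e_q^-}(r)+o(1).
$$
\item[(b)] If $e_q^-\le e_q^+$ at all dyadic radii in $[\rho,r]$, then $e(\rho)\le2(\rho/r)^{q-1+\alpha}e(r)$.
\item[(c)] $e_0^-=o(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:scale}, Lemma~\ref{lem:normal} and the definition of $b$,
\begin{equation}\label{eq:dyn}
|g^{(i)}_{x,r/2}|=2^{\kappa-i}|g^{(i)}_{x,r}|+o(e(r)),\qquad b(r/2)=\max\{2^{-\tau}b(r),o(e(r))\}.
\end{equation}
Hence
$$
e_q^-(r/2)\ge2^{1-q}e_q^-(r)-o(e(r)),\qquad e_q^+(r/2)\le2^{1-q-\alpha}e_q^+(r)+o(e(r)).
$$
This gives (a). For $q=0$, the hypothesis of (a) would force $e_0^-$ to grow geometrically as the radius decreases. Since $e_0^-$ is bounded and $\eta$ is arbitrary, (c) follows.

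In (b) we have $e\le2e_q^+$ at each radius $s$ in question. If $q=\ell$, \eqref{eq:dyn} gives exactly $b(s/2)=2^{-\tau}b(s)$. If $q<\ell$, it gives $e_q^+(s/2)\le(2^{-q}+o(1))e_q^+(s)$. In both cases $e_q^+(s/2)\le2^{1-q-\alpha}e_q^+(s)$, and (b) follows by iteration.
\end{proof}

\begin{lemma}[Change of center]\label{lem:center}
Let $x,x'\in E$, and suppose that $\xi=(\xi_t,\xi_y):=(x'-x)/r$ satisfies $|\xi|\le1/8$. Use primes for quantities at $(x',r)$. Then $e'$ and $e$ are comparable, and
$$
g(t,y)-g'(t-\xi_t,y)=O(b)+o(e),\qquad Y(t)-\xi_y-Y'(t-\xi_t)=O(e).
$$
\end{lemma}

\begin{proof}
Inclusion of balls shows that $b'$ and $b$ are comparable. In $B'_{1/4}$, the difference $F_r-F_r'(\cdot-\xi)$ is generated by the part of $\mu$ in the symmetric difference of $B_r'(x)$ and $B_r'(x')$. So it is $O(\nu(2r))=O(b)$. By \eqref{eq:P},
$$
P^\ge-(P')^{\ge}(\cdot-\xi)=O(\epsilon),\qquad\epsilon:=b+|P^<|+|(P')^<|.
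$$
For $|t|,|y|\le1$, the derivative of $y\mapsto\D P^\ge(t,y)$ is within $1/2$ of the identity. By \eqref{eq:nf}, this map is $O(\epsilon)$ both at $Y(t)$ and at $\xi_y+Y'(t-\xi_t)$. Hence these two polynomials differ by $O(\epsilon)$, and
$$
P^\ge(t,y+Y(t))-(P')^{\ge}\big(t-\xi_t,y+Y'(t-\xi_t)\big)=O(\epsilon).
$$
Taking the terms of degree less than $\kappa$ in $y$, we get $g(t,y)-g'(t-\xi_t,y)=O(\epsilon)$. Finally, $\epsilon=b+o(e+e')$ by Lemma~\ref{lem:scale}(c). All the assertions follow.
\end{proof}

\section{Higher regularity: proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
Fix a small radius $r_1$. Let $E_0$ be the set of $x\in E$ such that $|g_{x,r}|\le b(x,r)$ for all dyadic $r\le r_1$.

\emph{Step 1: Whitney's extension.} On $E_0$, Lemma~\ref{lem:scale}(b) gives $\nu\le e\le Cr^\tau$. Thus $m(r)\le Cr^{k+\alpha}$, and $|a_i(r)-a_i(0)|\le Cr^{k+\alpha-i}$ for $i\le k$. By \eqref{eq:P}, Lemma~\ref{lem:pot}(c) and the bound $F_r\ge-Ce$,
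$$
\Big|w(z)-\sum_{i\le k}a_i(0)(z-x)\Big|\le C|z-x|^{k+\alpha},\qquad x\in E_0.
$$
Let $\Phi\in C^{k,\alpha}$ be a Whitney extension of these polynomials. Then
$$
S=\{\D\Phi=0,\ \det\partial_y\D\Phi\ne0\}
$$
is a $d$-dimensional $C^{\ell,\alpha}$ manifold containing $E_0$. If $E_0$ is empty, any manifold will do.

\emph{Step 2: The remaining points.} Fix $x\in E\setminus E_0$. By Lemma~\ref{lem:scale}(a), $b/e\to0$ at $x$. So any sequence $r_l\to0$ has a subsequence along which $g/e\to g_\infty\ne0$. Let $\xi$ be an accumulation point of the sets $r_l^{-1}(E-x)\cap B'_{1/8}$ along this subsequence.

In the notation of Lemma~\ref{lem:center}, $g'(0,y)$ has degree less than $\kappa$, so it is $o(e)$ by Lemma~\ref{lem:scale}(c). Hence $g_\infty(\xi_t,\cdot)\equiv0$. This confines $\xi_t$ to a proper algebraic subset of $\R^d$. Also, $\xi$ lies in the tangent plane at $x$ of the $C^1$ graph containing $E$. So the accumulation points form a compact set of dimension at most $d-1$.

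It follows that the Hausdorff content satisfies $\H^s_\infty(E\cap B'_r(x))/r^s\to0$ for each $s>d-1$ and each $x\in E\setminus E_0$. On the other hand, any set has positive upper density for $\H^s_\infty$ at $\H^s$-almost all of its points \cite[2.10.19]{Fe}. Thus $\H^s(E\setminus E_0)=0$.

For smooth data, take $\alpha=1/2$ and replace $E_0$ by the intersection of the sets $E_0$ over all $k\ge\kappa$. Its complement in $E$ still has dimension at most $d-1$, and Step 1 now gives $\Phi\in C^\infty$.
\end{proof}

For the rest of this section $d=1$. The next lemma says that a cluster of $q+1$ points of $E$ forces $q$ additional orders of vanishing.

\begin{lemma}[Clusters]\label{lem:cluster}
Let $0\le q\le\ell$ and $\eta>0$. There is $\epsilon>0$ with the following property. If $r\le\epsilon$, and $Z\subset E$ has $q+1$ points and diameter at most $\epsilon r$, then $e_q^-(x,r)\le\eta\,e_q^+(x,r)$ for $x\in Z$.
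\end{lemma}

\begin{proof}
We use induction on $q$. The case $q=0$ is Lemma~\ref{lem:scale}(c). Suppose that the statement first fails at some $q\ge1$, along points $x_l\in Z_l$ and radii $r_l\to0$ with $\diam Z_l/r_l\to0$.

Choose $\rho_l$ with $\rho_l/16<\diam Z_l\le\rho_l/8$. By Lemma~\ref{lem:scale}(a), $e_q^+/e\to0$ at $(x_l,\rho_l)$. Along a subsequence, we therefore have $b/e\to0$ and $g/e\to g_\infty\ne0$ at $(x_l,\rho_l)$, where
$$
g_\infty=\sum_{|\beta|<\kappa}g_\beta(t)y^\beta,\qquad\deg g_\beta<\kappa-|\beta|+q.
$$
We may assume that the points of $\rho_l^{-1}(Z_l-x_l)$ converge. Let $\xi^1,\dots,\xi^h$ be the distinct limits, and let $q_i+1$ of the points tend to $\xi^i$. Then $h\ge2$ and $\sum(q_i+1)=q+1$, so each $q_i<q$. The numbers $\xi_t^i$ are distinct, since $E$ lies on a Lipschitz graph.

Take $x_l'$ in the $i$-th group. By the induction hypothesis, $e^-_{q_i}/e\to0$ at $(x_l',\rho_l)$. By Lemma~\ref{lem:center}, all derivatives of $g_\infty$ of order less than $\kappa+q_i$ vanish at $(\xi^i_t,0)$. So the number of zeros of $g_\beta$, counted with multiplicity, is at least
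$$
\sum_{i=1}^h(\kappa-|\beta|+q_i)\ge\kappa-|\beta|+(h-1)+\sum_{i=1}^hq_i=\kappa-|\beta|+q.
$$
Hence every $g_\beta$ is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii)]
The set $E$ is the graph of a function $y$ over a compact subset of the $t$-axis. Divided differences on $Z\subset E$ are taken with respect to $t$. For $x=(x_t,x_y)\in E$, let
$$
\Y_{x,r}(t)=x_y+rY_{x,r}\big((t-x_t)/r\big).
$$
By \eqref{eq:scale} and Lemma~\ref{lem:center}, for $|t-x_t|\le r$, $|x'-x|\le r/8$ and $q\ge0$,
\begin{equation}\label{eq:Y}
|\partial_t^q(\Y_{x,r}-\Y_{x,r/2})|+|\partial_t^q(\Y_{x,r}-\Y_{x',r})|\le Cr^{1-q}e(x,r).
\end{equation}
Fix a small radius $r_1$. Let $0\le q\le\ell$, let $Z\subset E$ have $q+1$ points, and let $x\in Z$. We claim that
\begin{equation}\label{eq:dd}
|(y-\Y_{x,r})[Z]|\le Cr^{1-q}e(x,r)\qquad\text{if }\ 8\diam Z\le r\le r_1.
\end{equation}

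For $q=0$ the left-hand side is zero. Let $q\ge1$ and assume the claim for $q-1$. Choose $\rho\le r$ with $\rho/16<\diam Z\le\rho/8$. Let $Z'$ be $Z$ with its first or its last point removed. Applying the claim at a point of $Z'$ and changing the center by \eqref{eq:Y}, we get $|(y-\Y_{x,\rho})[Z']|\le C\rho^{2-q}e(x,\rho)$. The recursion for divided differences then gives
\begin{equation}\label{eq:dd2}
|(y-\Y_{x,\rho})[Z]|\le C\rho^{1-q}e(x,\rho).
\end{equation}
By Lemma~\ref{lem:cluster}, $e_q^-\le e_q^+$ at all dyadic radii in $[C\rho,r_1]$. The values of $e$ at consecutive dyadic radii are comparable. So Lemma~\ref{lem:scale}(b) yields
\begin{equation}\label{eq:decay}
e(x,s)\le C(s/r)^{q-1+\alpha}e(x,r)\qquad\text{for dyadic }s\in[\rho,r].
\end{equation}
The sum of $s^{1-q}e(x,s)$ over these $s$ is therefore at most $Cr^{1-q}e(x,r)$. Now \eqref{eq:dd} follows from \eqref{eq:Y} and \eqref{eq:dd2}.

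Next let $Z$ have $\ell+2$ points and diameter at most $r_1/8$. The proof of \eqref{eq:dd2} remains valid with $q=\ell+1$, and $\Y_{x,\rho}[Z]=0$ because $\Y_{x,\rho}$ has degree at most $\ell$. Applying Lemma~\ref{lem:cluster} to $\ell+1$ of the points, we also have \eqref{eq:decay} with $q=\ell$ and $r=r_1$. Thus
$$
|y[Z]|\le C\rho^{-\ell}e(x,\rho)\le C\rho^{\tau-\ell}\le C(\diam Z)^{\alpha-1}.
$$
Finally, \eqref{eq:dd} with $r=r_1$ and the recursion formula show that all divided differences of order at most $\ell$ are bounded. So the last estimate also holds when $\diam Z>r_1/8$.

By Merrien's theorem, $y$ has a $C^{\ell,\alpha}$ extension, and we take its graph as $S$. For smooth data this holds for every $\ell$ with the same set $E$, so $y$ has a $C^\infty$ extension.
\end{proof}

\section{A counterexample in dimension four}

The count of zeros in Lemma~\ref{lem:cluster} fails for $d=2$, where a polynomial of degree comparable to $J$ can have $J^2$ isolated zeros. We place small components of the coincidence set at such zeros, and use their potential to create many singular points along a line.

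The notation of this section is independent of the preceding ones. The thin space is $\R^3\subset\R^4$, with points $z=(s,t,y)$, and $U^\mu=\int|\cdot-\,\eta|^{-2}d\mu(\eta)$.

\begin{lemma}[Building block]\label{lem:block}
There is an integer $N$ such that for all small $r>0$ one can find a polynomial $f$ on $\R^3$ and a measure $\mu\ge0$ supported in $B'_{Cr}$ with the following properties.
\begin{enumerate}
\item[(a)] The degree of $f$ is bounded, and $U^\mu$ is continuous in $\R^4$. As $r\to0$, $|f-y^2|+\mu(\R^3)+\sup U^\mu\to0$.
\item[(b)] The function $w=f+U^\mu$ is nonnegative on $\R^3$ and vanishes on $\supp\mu$.
\item[(c)] It also vanishes at points $(s_i,0,y_i)\in B'_{Cr}\setminus\supp\mu$, $s_0<\dots<s_N$, at which $\partial_y^2w>0$. The $N$-th divided difference of the $y_i$ with respect to the $s_i$ has absolute value at least $c/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
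\emph{Step 1: Point masses.} For a large odd integer $J$, put
$$
A=(J^2-1)/2,\qquad D=12J+1,\qquad N=5D+3.
$$
We fix $J$ so that $1000N\le A$. Let $a_i=100i$ for $0\le i\le N$, and let $\mathcal A$ be the set of the other integers in $[-A,A]$. Every integer $a\in[-A,A]$ is uniquely of the form $a'+Ja''$ with integers $|a'|,|a''|<J/2$. For small $h>0$, put $h_a=h(1+a''/J)^{1/2}$.

Call masses $(m_a)_{a\in\mathcal A}$ \emph{admissible} if $m_{a_i-1}=m_{a_i+1}\in[\frac34,\frac54]$ for all $i$, and all the other masses equal $1$. For $x\in\R$ set
$$
V(x)=\sum_{a\in\mathcal A}\frac{m_a}{(x-a)^2+h_a^2},\qquad Q(x)=\frac{\pi^2}3\Big(1-\frac{x^2}{A^2}\Big),
$$
and $W(x)=\big((x+A)^2+h_{-A}^2\big)^{-2}$. We fix $h$ so small that $W^{(N)}\ne0$ on $[-1,A]$ and, for all admissible masses,
\begin{gather}
\Big|\min_{|x-a_i|\le1}(V-Q)+2-m_{a_i-1}-m_{a_i+1}\Big|\le\frac1{10},\label{eq:gap}\\
V-Q\ge1\quad\text{on }[-A,A]\setminus\bigcup_i[a_i-1,a_i+1].\label{eq:nogap}
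\end{gather}

To see that this is possible, consider the limit $h=0$, in which $W=(x+A)^{-4}$. Let $m=m_{a_i\pm1}$. For $|x|<1$, $V(a_i+x)$ differs by less than $0.01$ from
$$
\frac m{(x-1)^2}+\frac m{(x+1)^2}+\sum_{l\in\mathbb Z,\ |l|\ge2}\frac1{(x-l)^2}.
$$
This function is even and convex, with minimum $2m-2+\pi^2/3$. Also $|Q(a_i+x)-\pi^2/3|<0.04$. This gives \eqref{eq:gap}. A point in \eqref{eq:nogap} lies between two consecutive integers of $\mathcal A$, and there $V\ge6$ when $h=0$.

\emph{Step 2: The polynomial.} For $v\in\R^2$, put $v''=J(v_2^2/h^2-1)$ and $v'=v_1-Jv''$. The \emph{nodes} $(a,\pm h_a)$, $|a|\le A$, are exactly the points at which $v'$ and $v''$ are both zeros of $q(x)=\prod_{|l|<J/2}(x-l)$. Let $\chi_a(v)$ be $(v_2/h_a)^2$ times the product of the Lagrange polynomials in $v'$ and $v''$ associated with $a'$ and $a''$. Then $\deg\chi_a\le4J$ and $\chi_a(b,\pm h_b)=\delta_{ab}$. Put
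$$
g(v)=(1+|v|^2)^{2J}\Big(v_2^2\big(q(v')^2+q(v'')^2\big)+\sum_{i=0}^N\chi_{a_i}^2\Big).
$$
All these polynomials are even in $v_2$ and have degree less than $D$. The polynomial $g\ge0$ vanishes exactly on $\{v_2=0\}$ and at the nodes with $a\in\mathcal A$. Outside the discs of radius $h/4$ about these nodes,
\begin{equation}\label{eq:g}
v_2^2+\sum_a|\chi_a|\le Cg.
\end{equation}

Now let $v=(s,t)/r$ and $\gamma=r^{2D+2}$. For parameters $\lambda_a\in[-\gamma,\gamma]$, $a\in\mathcal A$, define
$$
f=\big(y-r^D\chi_{-A}(v)\big)^2+r^Dg(v)-\sum_{a\in\mathcal A}\lambda_a\chi_a(v)-\gamma^2Q(v_1).
$$
As a polynomial in $(s,t,y)$, $f=y^2+O(r)$.

For $a\in\mathcal A$, let $\Omega_a$ be the set of $z$ for which $v$ lies in one of the two discs about $(a,\pm h_a)$. On $\Omega_a\cap\{f\le0\}$ we have, as $r\to0$,
\begin{equation}\label{eq:island}
v=(a,\pm h_a)+o(1),\qquad y=r^D(\delta_{a,-A}+o(1)),\qquad f\ge-\lambda_a-o(\gamma).
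\end{equation}
So the function equal to $f^-$ on $\bigcup\Omega_a$ and to $0$ elsewhere on $\R^3$ is continuous, with compact support. Its least nonnegative superharmonic majorant in $\R^4$ is a continuous potential $U^\mu\le C\gamma$. This potential is even in $t$ and depends continuously on $\lambda$ in the uniform norm. The function $w=f+U^\mu$ is nonnegative on $\bigcup\Omega_a$, and it vanishes on $\supp\mu\subset\bigcup\Omega_a\cap\{f\le0\}$.

\emph{Step 3: Choice of the parameters.} Put $m_a=\mu(\Omega_a)/(\gamma r)^2$. This is a continuous function of $\lambda$. If $\lambda_a=-\gamma$, then $m_a=0$ by \eqref{eq:island}.

Suppose that $\lambda_a=\gamma$. Then $U^\mu\ge-f\ge\gamma/2$ on a three-dimensional ball of radius $c\sqrt\gamma$ about $(ra,rh_a,r^D\delta_{a,-A})$. By \eqref{eq:island}, each $\mu|_{\Omega_b}$ is carried by two sets of diameter $o(r)$. Since $U^\mu\le C\gamma$, its mass is $o(\gamma r^2)$. So the sets $\Omega_b$, $b\ne a$, contribute only $o(\gamma)$ to $U^\mu$ on the ball. Averaging over the ball gives $\gamma\le C\mu(\Omega_a)/\gamma$. Hence $m_a\ge c/r^2>2$.

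Define
$$
\Psi(x)=\gamma^{-2}\min_{y\in\R}w(rx,0,y),\qquad\Psi_i=\min_{|x-a_i|\le1}\Psi(x).
$$
Let $\beta_i$ be the point of $[-\frac12,\frac12]$ nearest to $\Psi_i+2-m_{a_i-1}-m_{a_i+1}$. It is continuous in $\lambda$. By the Poincar\'e--Miranda theorem, we can choose $\lambda$ so that
$$
m_{a_i\pm1}=1-\beta_i/2\quad\text{for all }i,\qquad m_a=1\quad\text{for all other }a\in\mathcal A.
$$
These masses are admissible. Thus, in the slab $|v_2|\le h/4$, the derivatives of $U^\mu$ of order $l\le2$ are $O(\gamma^2r^{-l})$. Since
$$
w(rx,0,y)=y^2-\gamma^2Q(x)+U^\mu(rx,0,y),
$$
we obtain $\Psi=V-Q+o(1)$ on $[-A,A]$. By \eqref{eq:gap}, the truncation in the definition of $\beta_i$ has no effect. Therefore $\beta_i=\Psi_i+\beta_i$, that is, $\Psi_i=0$ for every $i$.

\emph{Step 4: Verification.} Part (a) is clear. By \eqref{eq:nogap}, and because $Q\le0$ outside $[-A,A]$, we have $w\ge0$ on $\{t=0\}$. In the slab $|v_2|\le h/4$, \eqref{eq:g} and the evenness of $U^\mu$ in $t$ give
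$$
w(s,t,y)\ge w\big(s,0,y-r^D\chi_{-A}(v)\big)+(r^D-C\gamma)g(v)\ge0.
$$
Outside this slab and outside $\bigcup\Omega_a$, \eqref{eq:g} gives $f>0$. This proves (b).

Since $\Psi_i=0$, $w$ has a zero $z_i=(rx_i,0,y_i)$ with $|x_i-a_i|\le1$ and $y_i=O(\gamma)$. There $\partial_y^2w=2+o(1)$. The equation $\partial_yw(z_i)=0$ reads
$$
y_i=\int\frac{y_i-\eta_3}{|z_i-\eta|^4}\,d\mu(\eta).
$$
By \eqref{eq:island} and $m_{-A}=1$, it follows that
$$
y_i=-\gamma^2r^{D-2}\big(W(x_i)+o(1)\big)=-r^{N-1}\big(W(x_i)+o(1)\big).
$$
The $x_i$ are uniformly separated. So the $N$-th divided difference of the $y_i$ with respect to $s_i=rx_i$ is $-r^{-1}\big(W^{(N)}(x)/N!+o(1)\big)$ for some $x\in[-1,A]$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
It suffices to treat $n=4$, and then to add variables on which nothing depends. Let $z_l=(2^{-l},0,0)$. Take cutoff functions $0\le\zeta_l\le1$ equal to $1$ near $z_l$ and supported in the disjoint balls $B'_{2^{-l-2}}(z_l)$.

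Let $(f_l,\mu_l)$ be the block of Lemma~\ref{lem:block}, translated to $z_l$. We take its scale $r$ so small that $\zeta_l=1$ in $B'_{2Cr}(z_l)$, the divided difference in (c) exceeds $l$ in absolute value, and
$$
\|\zeta_l(f_l-y^2)\|_{C^l(\R^3)}+\|(1-\zeta_l)U^{\mu_l}\|_{C^l(\R^3)}+\sup U^{\mu_l}\le8^{-l}.
$$
Set
$$
u=\sum_lU^{\mu_l},\qquad\phi=-y^2-\sum_l\zeta_l(f_l-y^2)+\sum_l(1-\zeta_l)U^{\mu_l}.
$$
Then $\phi\in C^\infty(\R^3)$, and on $\R^3$
$$
u-\phi=\Big(1-\sum_l\zeta_l\Big)y^2+\sum_l\zeta_l(f_l+U^{\mu_l}).
$$
So $u$ is a solution. Moreover $u-\phi=y^2+O(|z|^3)$, and hence $0\in\Sigma_2^2$.

The set $\Sigma_2$ contains the $t$-axis and the negative $s$-axis. A $C^N$ surface containing $\Sigma_2$ near $0$ would therefore be a graph over the $(s,t)$-plane. The $N$-th divided differences of its $y$-component along $\{t=0\}$ would be bounded near $0$. But $\Sigma_2$ also contains the points in (c) of every block, which is a contradiction.
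\end{proof}

\part{Quasianalytic Obstacles}\label{part:3}

\section{Points of infinite order: statement of the main result}

In this part $\M=\{\xi_n=0\}$. Let $1=M_0\le M_1\le\cdots$ be a logarithmically convex sequence. The Denjoy--Carleman class $C^M$ consists of the smooth functions $\phi$ that satisfy
$$
|\partial^\beta\phi|\le A^{|\beta|+1}|\beta|!\,M_{|\beta|}\quad\text{for all }\beta
$$
on each compact set, with $A$ depending on the set. By the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{Ho}, it is quasianalytic if and only if
\begin{equation}\label{eq:qa}
\sum_j\frac1{jM_j^{1/j}}=\infty,\qquad\text{or equivalently}\qquad\sum_j\frac{M_{j-1}}{jM_j}=\infty.
\end{equation}

\begin{theorem}[The entire singular set]\label{thm:C}
If $C^M$ is quasianalytic and $\phi\in C^M$, then every solution satisfies $\Sigma=\bigcup_\kappa\Sigma_\kappa$. In particular, $\Sigma$ is covered by countably many $C^1$ manifolds of dimension at most $n-2$, and by countably many smooth curves if $n=3$.

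If $C^M$ is not quasianalytic, then every compact set $E\subset\M$ with $\H^{n-1}(E)=0$ is the singular set of a solution with obstacle in $C^M$.
\end{theorem}

The proof propagates smallness in steps whose lengths have a divergent sum, as in Bang's proof of the Denjoy--Carleman theorem \cite{Ba}. We use two further known facts. For a smooth obstacle, solutions are $C^{1,1/2}$ on each side of $\M$, up to $\M$ \cite{AC,CSS}. Also, the Cauchy problem is H\"older stable \cite{ARRV}: if $h$ is harmonic in $B_1^+$, $\|h\|_{C^1(\overline{B_1^+})}\le1$, and $|h|+|\nabla h|\le\epsilon$ on $B_1'$, then $|h|\le C\epsilon^\theta$ in $B^+_{1/2}$. Here $C$ and $\theta>0$ depend only on $n$.

\section{Points of infinite order: proofs}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume \eqref{eq:qa}, and suppose that $0\in\Sigma$ belongs to no $\Sigma_\kappa$. We may take $u$ even, because its odd part is harmonic, and defined in $B_2$. For $x\in\overline{B'_{1/2}}$, let $Q_{x,j}$ be the even harmonic extension of the Taylor polynomial of $\phi$ at $x$ of degree $j-1$.

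By Lemma~\ref{lem:point}, $\mu(B_r')$ and $\sup_{B_r'}(u-\phi)$ decay faster than any power of $r$. Since $\mu$ has a bounded density, the potential of $\mu|_{B'_r}$ does so too. Expanding the kernel, we see that $u$ has even harmonic Taylor polynomials of all orders at $0$. On $\M$ they agree with those of $\phi$. Thus
\begin{equation}\label{eq:flat}
u(\xi)-Q_{0,j}(\xi)=O(|\xi|^j)\quad\text{for each fixed }j.
\end{equation}
We will deduce that $u=\phi$ in $B'_{1/2}$, which contradicts $0\in\Sigma$. Below, $C$ and $\theta\in(0,1)$ may change from line to line, but they do not depend on $j\ge2$ or on $x$.

\emph{Step 1: A three spheres inequality.} Put $\rho_j=c_0M_j^{-1/j}$, with $c_0$ small. We have $M_i\le M_j^{i/j}$ for $i\le j$. The even harmonic extension $q\mapsto\sum_l(-\xi_n^2)^l\Delta^lq/(2l)!$ has norm at most $C^i$ on polynomials of degree $i$. Hence $|Q_{x,j}|\le C$ in $B_{\rho_j}(x)$. By Taylor's formula, for $\rho\le\rho_j$,
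$$
|\phi-Q_{x,j}|+\rho|\nabla'(\phi-Q_{x,j})|\le\eta(\rho):=C\big(\rho/(4\rho_j)\big)^j\quad\text{in }B'_\rho(x),
$$
where $\nabla'$ is the tangential gradient.

Let $v$ be the solution with zero obstacle in $B_\rho(x)$ and boundary values $u-Q_{x,j}+\eta$, where $\eta=\eta(\rho)$. The comparison principle gives $|u-Q_{x,j}-v|\le\eta$. Let $h(\rho)$ be the quadratic mean of $u-Q_{x,j}$ on $\partial B_\rho(x)$. The properties of $v$ recalled in Section~\ref{sec:known} give
\begin{equation}\label{eq:three}
\begin{gathered}
h(\rho/2)\le\sqrt{(h(\rho)+\eta)(h(\rho/4)+\eta)}+\eta,\\
\sup_{B_{\rho/2}(x)}|u-Q_{x,j}|\le C(h(\rho)+\eta).
\end{gathered}
\end{equation}

\emph{Step 2: Smallness at the origin.} Take $x=0$. For $i\ge0$ put $h_i=h(2^{-i}\rho_j)$ and $W_i=2^{-ij/4}\exp(-2^{-i})$. By \eqref{eq:flat}, $h_i/W_i$ attains its maximum $S$ at some $i$. If $i=0$, then $S\le C$. If $i\ge1$, we use
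$$
\sqrt{W_{i-1}W_{i+1}}=W_i\exp(-2^{-i-2}),\qquad\eta(2^{1-i}\rho_j)\le C2^{-i}\min_{|l-i|\le1}W_l.
$$
Then \eqref{eq:three} gives $S\le S\exp(-2^{-i-2})+C2^{-i}$, and again $S\le C$. With $\sigma_j:=\rho_j/16$, we conclude that
\begin{equation}\label{eq:start}
|u-Q_{0,j}|\le C2^{-j/4}\quad\text{in }B_{4\sigma_j}.
\end{equation}

\emph{Step 3: Propagation.} Let $\epsilon(0)=0$ and
$$
\epsilon(R)=\sup_{B'_R}\big(|u-\phi|+|\nabla'(u-\phi)|+|\partial_{\xi_n}u|\big).
$$
We claim that
\begin{equation}\label{eq:prop}
\epsilon(R+\sigma_j)\le C\sigma_j^{-1}\big(\epsilon(R)+2^{-j}\big)^\theta,\qquad0\le R\le1/2.
\end{equation}
Suppose first that $R\ge\sigma_j$, and let $|x|\le R-\sigma_j$. Apply the stability of the Cauchy problem to $u-Q_{x,j}$ in $B^+_{\sigma_j}(x)$. Then apply the first inequality in \eqref{eq:three} four times, and the second once. This gives
$$
|u-Q_{x,j}|\le C(\epsilon(R)+2^{-j})^\theta\quad\text{in }B_{4\sigma_j}(x).
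$$
After rescaling by $\sigma_j$, the functions $u-Q_{x,j}$ in $B^+_{3\sigma_j}(x)$ and $u-\phi$ in $B'_{3\sigma_j}(x)$ are bounded in $C^{1,1/2}$. By interpolation, the quantity defining $\epsilon$ is bounded in $B'_{2\sigma_j}(x)$ by the right-hand side of \eqref{eq:prop}. These balls cover $B'_{R+\sigma_j}$. If $R<\sigma_j$, the same interpolation applied to \eqref{eq:start} gives \eqref{eq:prop}.

\emph{Step 4: Conclusion.} Fix an integer $L\ge2/\theta$. Let $\mathcal J$ be the set of powers $j$ of $L$ with $\sigma_j\ge1/j$. The sequence $\sigma_j$ is nonincreasing. By \eqref{eq:qa} and Cauchy's condensation test, its sum over all powers of $L$ diverges. The powers outside $\mathcal J$ contribute a finite amount, so $\sum_{j\in\mathcal J}\sigma_j=\infty$. For large $j\in\mathcal J$ and $R\le1/2$, \eqref{eq:prop} shows that
$$
\epsilon(R)\le2^{-j}\quad\Longrightarrow\quad\epsilon(R+\sigma_j)\le2^{-j/L}.
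$$
Given a large $j_0$, choose $j_1>\dots>j_p\ge j_0$ in $\mathcal J$ with $\sum_i\sigma_{j_i}\ge1/2$. Since $j_{i+1}\le j_i/L$, we can apply the implication successively, starting from $R=0$. We obtain $\epsilon(1/2)\le2^{-j_0/L}$. Hence $\epsilon(1/2)=0$, as desired.

\emph{Step 5: The converse.} If \eqref{eq:qa} fails, the nonincreasing sequence $l_j=M_{j-1}/(jM_j)$ is summable. For $\delta>0$, take the infinite convolution of the normalized indicator functions of intervals of lengths $\delta,\min\{\delta,l_1\},\min\{\delta,l_2\},\dots$. By \cite[Theorem 1.3.5]{Ho}, it is a nonzero nonnegative function whose $j$-th derivative is at most $C_\delta2^jj!M_j$. The length of its support tends to $0$ with $\delta$.

Choose countably many translated tensor products of such functions, supported in $\M\setminus E$, whose positivity sets cover $\M\setminus E$. Let $-\phi$ be their sum with sufficiently small positive coefficients. Then $\phi\in C^M$, and $u\equiv0$ is a solution with $\Sigma=\Lambda=E$.
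\end{proof}

\section*{Concluding remarks and open problems}

For $n=3$, the results above identify the sets $\Sigma_\kappa$ locally, for $C^{k,\alpha}$ and for $C^\infty$ data. For $n\ge4$, two questions are not answered here.

\subsection*{Countable coverings}
Theorem~\ref{thm:counter} excludes a single smooth manifold through all of $\Sigma_2$. It says nothing about countable unions, and the points constructed in Lemma~\ref{lem:block} are not claimed to lie in the top stratum. We do not know whether, for smooth data, each $\Sigma^d_\kappa$ is covered by countably many smooth $d$-dimensional manifolds with no exceptional set.

\subsection*{Points that are not definite}
Theorem~\ref{thm:A} applies to all strata, but Theorem~\ref{thm:B} does not apply when $p_x$ has zeros off its spine. This can happen only for $\kappa\ge4$ and $d\le n-3$. The measure $-\Delta u$ may then concentrate near those zeros at every scale, and the polynomial $g$ of Lemma~\ref{lem:normal} no longer controls it.

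\end{document}
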